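# Weitzenböck formulas and Brin's holonomy conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brin conjectured in 1982 that the frame flow of a closed negatively curved $n$-manifold with holonomy $\mathrm{SO}(n)$ is ergodic. We prove this for real-analytic four-manifolds, with no pinching assumption, and more generally for four-dimensional metrics conformal to an analytic one. For smooth metrics, we prove it in every dimension when the curvature operator is nonpositive, and in dimensions $4$ and $4\ell+2$ when the pinching exceeds $2/11$. The proofs use the universal Weitzenböck formula and two nonlinear versions of it.

## 1. Introduction

Throughout, $(M^n,g)$ is a smooth, closed, connected, oriented Riemannian manifold with sectional curvature $K<0$, and $n\ge4$. It is *$\delta$-pinched* if $-\kappa\le K\le-\delta\kappa$ for some $\kappa>0$. The *frame flow* moves an oriented orthonormal frame by parallel transport along the geodesic tangent to its first vector. It preserves the natural measure on the frame bundle $FM$. Reduced holonomy is a well-known obstruction to ergodicity, and Brin conjectured that it is the only one.

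**Conjecture** ([B, Conjecture 2.9]). *If the holonomy group of $M$ is $\mathrm{SO}(n)$, then the frame flow is ergodic.*

### Previous results

Brin and Gromov [BG] proved ergodicity for odd $n\ne7$. Brin [B] proved it for an open dense set of negatively curved metrics.

In the remaining dimensions, the known curvature criteria require pinching:

- Brin–Karcher [BK] and Burns–Pollicott [BP] treated $\delta$ close to $1$.
- Cekić, Lefeuvre, Moroianu and Semmelmann [CLMS] reached $0.2928\ldots$ for $n=4$, about $0.28$ for $n\equiv2\pmod 4$ with $n\ne134$, and between $0.49$ and $0.63$ in the other dimensions.
- H. Zhang and S. Zhang [ZZ] recently reached $\delta>1/4$ in all dimensions, proving Brin's separate quarter-pinching conjecture.

Each of these pinching conditions already excludes reduced holonomy. The holonomy conjecture also concerns the range $\delta\le1/4$, where ergodic and non-ergodic metrics coexist.

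### New results

**Theorem A.** *Let $n=4$, and suppose that $g$ is real-analytic, or merely conformal to a real-analytic metric. Then the frame flow is ergodic unless a finite cover of $M$ is Kähler. In particular, the conjecture holds for $g$.*

Einstein metrics are analytic, so Theorem A covers every negatively curved Einstein four-manifold. The Kähler structure may induce either orientation.

**Theorem B.** *In every dimension, the conjecture holds if the curvature operator of $g$ is nonpositive.*

This class contains the rank-one locally symmetric metrics and the Gromov–Thurston metrics. The pinching of the latter can be arbitrarily close to $0$.

**Theorem C.** *Let $n=4$ or $n\equiv2\pmod4$, and let $g$ be $\delta$-pinched with $\delta>2/11$. Then the frame flow is ergodic unless a finite cover of $M$ is Kähler.*

We do not prove the conjecture in full. In particular, arbitrary smooth metrics in dimension four remain open, because analyticity is used in Lemma 7.2. Nor do we discuss the Bernoulli property, which Brin also predicted.

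### Method

Semmelmann [S] proves that Killing forms on compact $G_2$- and $\mathrm{Spin}_7$-manifolds are parallel. He splits a solution into components that are again solutions, then applies to each a universal Weitzenböck formula whose coefficients are read off from highest weights.

Theorem B applies that scheme to invariants of the frame flow. Theorem C uses a pointwise version of the formula. For Theorem A we split a solution into *factors* instead of summands, and apply a logarithmic version of the formula to each factor. The two resulting inequalities are incompatible. The relation between Weitzenböck formulas and the Pestov identity used in [CLMS, ZZ] is explained in [CLMS2].

## 2. Results that we quote

Let $SM$ be the unit tangent bundle and let $N\to SM$ have fibre $v^\perp$ at $v$. Let $X$ denote covariant differentiation along the geodesic flow. A section $u$ is *invariant* if $Xu=0$.

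**(F1)** [GPSU, Theorem 4.1]. A smooth invariant section of a tensor bundle pulled back to $SM$ has finite *degree*: its expansion in spherical harmonics along the fibres is finite.

**(F2)** [BG], [CLMS, Theorem 3.8]; see also [ZZ, Proposition 2.1]. Suppose the frame flow is not ergodic. Then, after passing to a finite cover of $M$, the bundle $N$ carries a smooth invariant object of the following kind:

- if $n=4$ or $n\equiv2\pmod4$, a unit section $u$ with $u(-v)=-u(v)$;
- otherwise, an orthogonal complex structure ($n=7$), a $G_2$-structure ($n=8$), or a nonzero proper subbundle.

For $n=134$, [CLMS] also allows a reduction of $TS^{133}$ to the adjoint group of type $E_7$. No such reduction exists [M], [ZZ].

**(F3)** [N]. A complete simply connected nearly Kähler manifold is the product of a Kähler manifold and a strict nearly Kähler manifold. The second factor has positive Ricci curvature. Hence a closed nearly Kähler manifold with $K<0$ is Kähler.

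Identify $\Lambda^2\mathbb R^n$ with $\mathfrak{so}(n)$ by $(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a$. Write
$$R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}=\mathcal S(a\wedge b).$$
Thus $\mathcal S$ is minus the curvature operator, and $\langle\mathcal S(a\wedge b),a\wedge b\rangle=-K(a,b)$ for orthonormal $a,b$. We extend $\langle\,,\rangle$ complex bilinearly.

**(F4)** The universal Weitzenböck formula [S, §3], due for $\mathrm{SO}(n)$ to Gauduchon [G]. Let $V_\lambda$ be the irreducible $\mathrm{SO}(n)$-module of highest weight $\lambda=\sum\lambda_i\epsilon_i$. The decomposition $\mathbb C^n\otimes V_\lambda=\bigoplus V_\nu$ is multiplicity free, and each $\nu$ is of the form $\lambda\pm\epsilon_i$ or $\lambda$. Let $T_\nu$ be the corresponding components of $\nabla$ on the associated bundle. Then
$$q(R):=\sum_\alpha \xi_\alpha\,\mathcal S(\xi_\alpha)=-\sum_\nu b_\nu T_\nu^*T_\nu ,$$
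where $(\xi_\alpha)$ is an orthonormal basis of $\Lambda^2$. The Casimir eigenvalues give
$$b_{\lambda+\epsilon_i}=\lambda_i+1-i,\qquad b_{\lambda-\epsilon_i}=i+1-n-\lambda_i,\qquad b_\lambda=\tfrac{1-n}{2}.$$

## 3. Highest weight functions

Each frame $(e_1,\dots,e_n)$ identifies a tangent space with $\mathbb R^n$. Put $E_{ij}=e_i\wedge e_j$.

A vector $y\in\mathbb C^n$ defines a horizontal vector field $B(y)$ on $FM$. An element $\xi\in\mathfrak{so}(n,\mathbb C)$ defines a vertical vector field, also denoted $\xi$. These fields are divergence free, and $[\xi,B(y)]=B(\xi y)$. Set
$$z=e_1+ie_2,\qquad Z=B(z).$$
The structure equation $[B(e_1),B(e_2)]=-\mathcal S(E_{12})$ gives
$$[Z,\bar Z]=2i\,\mathcal S(E_{12}).\tag{1}$$

Let $\mathfrak t$ be spanned by $E_{12},E_{34},\dots$. Let $\mathfrak n$ be the sum of the positive root spaces, ordered so that $e_1+ie_2,\ e_3+ie_4,\dots$ have weights $\epsilon_1,\epsilon_2,\dots$. A function $f:FM\to\mathbb C$ *has weight* $\lambda$ if
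$$\mathfrak nf=0,\qquad E_{2j-1,2j}f=-i\lambda_jf\quad\text{for all }j.$$

The following is a pointwise counterpart of (F4).

**Lemma 3.1.** *If $f\not\equiv0$ has weight $\lambda$ and $Zf=0$, then at some frame*
$$\sum_j\lambda_j\langle\mathcal SE_{12},E_{2j-1,2j}\rangle\le0.$$

*Proof.* Work at a maximum of $|f|^2$. For $\xi\in\mathfrak n$ we have $0=\bar\xi|f|^2=\bar f\,\bar\xi f$, so $\bar{\mathfrak n}f=0$ there. Hence only the $\mathfrak t$-component of $\mathcal S(E_{12})$ contributes to $[Z,\bar Z]f$. Therefore
$$\begin{aligned}0&\ge\big(B(e_1)^2+B(e_2)^2\big)|f|^2=|\bar Zf|^2+\operatorname{Re}\big(\bar f\,[Z,\bar Z]f\big)\\&=|\bar Zf|^2+2|f|^2\sum_j\lambda_j\langle\mathcal SE_{12},E_{2j-1,2j}\rangle.\qquad\square\end{aligned}$$

## 4. Proof of Theorem B

Assume that $\mathcal S\ge0$ and that the frame flow is not ergodic. We show that the restricted holonomy group is not $\mathrm{SO}(n)$. We may therefore pass to finite covers freely.

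**An invariant form.** By (F2), there is a nonzero invariant section $\omega$ of $\Lambda^pN$ with $1\le p\le n-2$. In the case of a subbundle, take its volume form. The subbundle is orientable after a further cover, because $\pi_1(SM)=\pi_1(M)$.

After complexifying and projecting, we may assume that $\omega$ takes values in the bundle defined by an irreducible $\mathrm{SO}(n-1)$-summand of $\Lambda^p\mathbb C^{n-1}$. The highest weight of this summand has first entry $1$.

Let $\mathcal H$ be the space of polynomial sections of the corresponding homogeneous bundle over $S^{n-1}$. By Frobenius reciprocity and the branching rule, $\mathcal H$ is a multiplicity-free sum of modules $V_\lambda$ with
$$\lambda_1\ge1\ge|\lambda_i|\qquad(i\ge2).\tag{2}$$
By (F1), $\omega=\sum\omega_\lambda$ is a finite sum of sections of the associated bundles over $M$. Choose $\phi=\omega_\lambda\not\equiv0$ with $\lambda_1$ maximal.

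**The top equation.** We have $X\omega=\mathsf m(\nabla\omega)$, where $\mathsf m:\mathbb C^n\otimes\mathcal H\to\mathcal H$ is multiplication by linear functions. By maximality of $\lambda_1$, only $\nabla\phi$ contributes to the component of $X\omega$ in $V_{\lambda+\epsilon_1}$.

Let $v_\lambda$ be a highest weight vector. Then $\mathsf m(z\otimes v_\lambda)=\langle z,\cdot\rangle v_\lambda\ne0$. So $\mathsf m$ is injective on $V_{\lambda+\epsilon_1}\subset\mathbb C^n\otimes V_\lambda$, and
$$T_{\lambda+\epsilon_1}\phi=0.$$

**The Weitzenböck formula.** By (2), and since $2i\le n$ and $n\ge4$, all the other coefficients $b_\nu$ in (F4) are nonpositive. Writing $(\,,)$ for the Hermitian product, we obtain $\int_M(q(R)\phi,\phi)\ge0$.

On the other hand, take an orthonormal eigenbasis $\xi_\alpha$ of $\mathcal S$, with eigenvalues $s_\alpha\ge0$. As in the classical Gallot–Meyer argument,
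$$(q(R)\phi,\phi)=-\sum s_\alpha|\xi_\alpha\phi|^2\le0.$$
Thus the image of $\mathcal S$ annihilates $\phi$. That is, $R(a,b)\phi=0$ for all $a,b$.

**The section is parallel.** Regard $\phi$ as an equivariant function on $FM$, and put $f=(v_\lambda,\phi)$. This function has weight $\lambda$ and satisfies
$$Zf=(z\otimes v_\lambda,\nabla\phi)=0,\qquad [Z,\bar Z]f=0.$$
Hence $\int|\bar Zf|^2=-\int\bar f\,Z\bar Zf=0$.

The subspace $\{y\in\mathbb C^n:B(y)f=0\}$ is $\mathfrak n$-invariant and contains the lowest weight vector $\bar z$. It is therefore all of $\mathbb C^n$. Since the orbit of $v_\lambda$ spans $V_\lambda$, we get $\nabla\phi=0$.

The holonomy group thus fixes a nonzero vector in the nontrivial irreducible module $V_\lambda$. So the restricted holonomy group is not $\mathrm{SO}(n)$. $\square$

## 5. Invariant unit vectors and Theorem C

Suppose a tensor-valued function $w$ on the sphere $S_xM$ is represented by a polynomial of degree at most $k$. Its *symbol* $\sigma_kw$ is the homogeneous part of degree $k$, restricted to the complex null cone $\langle z,z\rangle=0$.

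Two representatives differ by a multiple of $|v|^2-1$, so the symbol is well defined. Symbols are multiplicative. Also, $\sigma_kw=0$ exactly when $w$ has a representative of degree less than $k$.

Let $u$ be the odd invariant unit section given by (F2). Its degree $k$ is odd. Put $y=\sigma_ku\not\equiv0$. Taking symbols in $\langle u,v\rangle=0$, $|u|^2=1$ and $Xu=0$ gives
$$\langle y(z),z\rangle=0,\qquad\langle y(z),y(z)\rangle=0,\qquad Z\big(y(z)\big)=0.\tag{3}$$

**Lemma 5.1.** *If $k=1$, then $M$ is Kähler. If $k\ge3$, then $z\wedge y(z)\not\equiv0$.*

*Proof.* If $k=1$, then $u(v)=Jv$, where $J$ is skew and orthogonal and $(\nabla_vJ)v=0$. So $J$ is nearly Kähler, and (F3) applies. This step is known; compare [BMS].

Suppose $k\ge3$ and $y(z)=f(z)z$ everywhere. On each punctured null cone, $f$ is holomorphic and homogeneous of degree $k-1$. As a function on $FM$, $f=\frac12\langle y(z),\bar z\rangle$ is smooth, has weight $(k-1)\epsilon_1$, and satisfies $Zf=0$. Lemma 3.1 then gives a plane with $K\ge0$, a contradiction. $\square$

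**Proof of Theorem C.** Suppose the flow is not ergodic, and take $u$ as above on a finite cover. By Lemma 5.1 it suffices to exclude $k\ge3$.

Assume $k\ge3$ and put $f=\langle y(z),e_3+ie_4\rangle$. We have $\mathfrak nz=0$ and $\mathfrak n(e_3+ie_4)\subset\mathbb Cz$. So (3) shows that $f$ has weight $k\epsilon_1+\epsilon_2$ and that $Zf=0$.

By Lemma 5.1, at some frame $y(z)$ has a nonzero component in the complex span of $e_3,\dots,e_n$. Rotating these vectors shows that $f\not\equiv0$. When $n=4$, we may have to reverse the orientation first.

Berger's inequality states that $|\langle\mathcal SE_{12},E_{34}\rangle|\le\frac23(1-\delta)\kappa$; see [CLMS, Lemma 2.1]. With Lemma 3.1 it gives
$$3\delta\le k\delta\le\tfrac23(1-\delta).$$
Hence $\delta\le2/11$, contrary to the hypothesis. $\square$

## 6. A logarithmic Weitzenböck formula in dimension four

From now on $n=4$. In this section $g$ is only assumed smooth. The spaces $\Lambda^+$ and $\Lambda^-$ have bases
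$$\begin{aligned}I_1&=E_{12}+E_{34},& I_2&=E_{13}-E_{24},& I_3&=E_{14}+E_{23},\\ J_1&=E_{12}-E_{34},& J_2&=E_{13}+E_{24},& J_3&=-E_{14}+E_{23}.\end{aligned}$$
The two triples commute with each other. They satisfy $[I_1,I_2]=2I_3$ and $[J_1,J_2]=2J_3$, and the cyclic permutations of these relations. The algebra $\mathfrak n$ is spanned by $P=I_2+iI_3$ and $Q=J_2+iJ_3$, and
$$[P,\bar P]=-4iI_1,\qquad[Q,\bar Q]=-4iJ_1.$$

Locally $TM\otimes\mathbb C=S^+\otimes S^-$, where $\Lambda^\pm$ acts on the rank-two spinor bundle $S^\pm$. The null vectors are the products $\pi\otimes\eta$.

For $a+b$ even, let $\mathcal P^{a,b}$ be the bundle of polynomials in $(\pi,\eta)\in S^+\times S^-$ of bidegree $(a,b)$. It is defined globally, even if $M$ is not spin. After a fixed choice in the model space, each frame determines a pair $(\pi,\eta)$, up to a common sign, with $\pi\otimes\eta=z$.

Let $L$ be a line bundle over $M$. A section $f$ of $\mathcal P^{a,b}\otimes L$ thus becomes an $L$-valued function on $FM$ with
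$$Pf=Qf=0,\qquad I_1f=-iaf,\qquad J_1f=-ibf.\tag{4}$$

The quadratic form of $\mathcal S$ is positive on the nonzero $\xi$ with $\langle *\xi,\xi\rangle=0$. By Finsler's lemma, known in this setting as Thorpe's trick [T], at each point $\mathcal S+\mu*$ is positive definite for some $\mu\in\mathbb R$. This condition is open, and convex in $\mu$. A partition of unity therefore gives $\mu\in C^\infty(M)$ and a constant $\gamma>0$ with
$$\mathcal S+\mu*\ \ge\ \gamma\,\mathrm{Id}.\tag{5}$$
Fix these and put $m=\int_M\mu$.

**Proposition 6.1.** *Let $L$ be a Hermitian line bundle with a unitary connection, and let $\theta$ be a smooth complex $1$-form. Suppose that a smooth section $f$ of $\mathcal P^{a,b}\otimes L$ is nonzero almost everywhere on $M$ and satisfies*
$$Zf=\theta(z)f.\tag{6}$$
*Then $(a-b)\,m\ge\gamma\,(a+b)\operatorname{Vol}(M)$.*

The conclusion does not depend on $L$ or $\theta$. This is what allows us to apply it to the factors of a solution.

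*Proof.* We regularize $\log|f|^2$ as in the proof of the Poincaré–Lelong formula. For $t>0$ put
$$\rho=\frac1{|f|^2+t},\qquad W=t\rho^2,\qquad\chi=\rho|f|^2.$$
Then $0\le\chi\le1$, and $\chi\to1$ almost everywhere on $FM$ as $t\to0$. Derivatives of $f$ are covariant, and products with $\bar f$ use the Hermitian metric.

For any complex vector field $Y$ we have $Y(\rho\bar f)=W\,Y\bar f-\rho^2\bar f^2\,Yf$. Hence
$$Y(\rho\bar f\,\bar Yf)-\bar Y(\rho\bar f\,Yf)=W\big(|\bar Yf|^2-|Yf|^2\big)+\rho\bar f\,(Y\bar Y-\bar YY)f.\tag{7}$$
In Steps 1–3, $\int$ denotes the average over one fibre of $FM\to M$.

*Step 1.* Taking $Y=P$ and $Y=Q$ in (7) and using (4) gives
$$\int W|\bar Pf|^2=4a\int\chi,\qquad\int W|\bar Qf|^2=4b\int\chi.\tag{8}$$

*Step 2.* Fix $\xi\in\Lambda^2T_xM$ and write it in the moving frame as $\xi=\sum x_jI_j+\sum y_jJ_j$. On the fibre, the vectors $(x_j)$ and $(y_j)$ are independent and uniformly distributed on spheres centred at $0$. Put
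$$p=x_2+ix_3,\qquad r=y_2+iy_3,\qquad h_\xi=\langle\xi,E_{12}\rangle=x_1+y_1,$$
and define the vertical field
$$Y_\xi=\tfrac12(\bar pP+\bar rQ).$$
By (4),
$$Y_\xi f=0,\qquad \xi f=-i(ax_1+by_1)f+\bar Y_\xi f.\tag{9}$$

The derivative of the frame components of $\xi$ along a vertical field $A\in\mathfrak{so}(4)$ is $-[A,\xi]$. Thus $I_2p=2ix_1$ and $I_3p=-2x_1$, so $Pp=0$ and $P\bar p=-4ix_1$. The same formulas hold for $Q,r,y_1$. The $I_j$ annihilate $r$, and the $J_j$ annihilate $p$. It follows that
$$\operatorname{div}Y_\xi=-2ih_\xi,\qquad[Y_\xi,\bar Y_\xi]f=-(a|p|^2+b|r|^2)f.$$
Integrating (7) with $Y=Y_\xi$ now gives
$$2i\int h_\xi\,\rho\bar f\,\bar Y_\xi f=\int W|\bar Y_\xi f|^2-\int\chi\,(a|p|^2+b|r|^2).$$
With (9), this becomes
$$2i\int h_\xi\,\rho\bar f\,\xi f=\int W|\bar Y_\xi f|^2+\int\chi\,\Theta_\xi,\tag{10}$$
where
$$\Theta_\xi=a(2x_1^2-x_2^2-x_3^2)+b(2y_1^2-y_2^2-y_3^2)+2(a+b)x_1y_1.$$
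The function $\Theta_\xi$ has average zero on the fibre.

*Step 3.* Let $\xi_\alpha$ be an orthonormal eigenbasis of $\mathcal S_x$, with eigenvalues $s_\alpha$. Then $\mathcal S(E_{12})=\sum s_\alpha h_{\xi_\alpha}\xi_\alpha$.

At each frame, $\xi\mapsto|\bar Y_\xi f|^2$ is a nonnegative quadratic form on $\Lambda^2$. Since $|I_j|^2=|J_j|^2=2$, its traces on $\Lambda^+$ and $\Lambda^-$ are $\frac14|\bar Pf|^2$ and $\frac14|\bar Qf|^2$. By (5),
$$\sum s_\alpha|\bar Y_{\xi_\alpha}f|^2\ge\tfrac14(\gamma-\mu)|\bar Pf|^2+\tfrac14(\gamma+\mu)|\bar Qf|^2.$$
Summing (10) with weights $s_\alpha$ and using (8), we obtain
$$\operatorname{Re}\int 2i\rho\bar f\,\mathcal S(E_{12})f\ \ge\ \int\chi\,\big(\gamma(a+b)-\mu(a-b)+\Theta\big).\tag{11}$$
Here $\Theta=\sum s_\alpha\Theta_{\xi_\alpha}$ depends linearly on $\mathcal S$. It is therefore a smooth function on $FM$. It is independent of $t$ and has average zero on every fibre.

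*Step 4.* Let $\Omega$ be the curvature of $L$. By (1),
$$(Z\bar Z-\bar ZZ)f=2i\,\mathcal S(E_{12})f+\Omega(z,\bar z)f.$$
The function $\Omega(z,\bar z)=-2i\,\Omega(e_1,e_2)$ is real and has average zero on every fibre. By (6), $W|Zf|^2=\chi(1-\chi)|\theta(z)|^2$.

Integrate (7) over $FM$ with $Y=Z$, discard the nonnegative term $W|\bar Zf|^2$, and use (11). This gives
$$0\ge\int_{FM}\chi\Big(\gamma(a+b)-\mu(a-b)+\Theta+\Omega(z,\bar z)-(1-\chi)|\theta(z)|^2\Big).$$
Let $t\to0$. By dominated convergence, the integrals of the last three terms tend to zero. What remains is the claimed inequality. $\square$

## 7. Proof of Theorem A

Suppose the frame flow is not ergodic. Pass to a finite cover and take $u,k,y$ as in Section 5. By Lemma 5.1, it suffices to derive a contradiction from $k\ge3$.

### The polynomial $F$

Let $[\,,]$ denote the invariant skew forms on $S^\pm$. We use the standard identifications $\Lambda^\pm\otimes\mathbb C=\operatorname{Sym}^2S^\pm$, normalized so that
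$$\begin{aligned}\langle\pi\otimes\eta,\pi'\otimes\eta'\rangle&=[\pi,\pi'][\eta,\eta'],\\(\pi\otimes\eta)\wedge(\pi'\otimes\eta')&=[\eta,\eta']\,\pi\pi'+[\pi,\pi']\,\eta\eta'.\end{aligned}$$

Since $y(z)$ is orthogonal to $z=\pi\otimes\eta$, at each $z\ne0$ we can write $y(z)=\alpha\otimes\eta+\pi\otimes\beta$. Put $F^+=[\pi,\alpha]$ and $F^-=[\eta,\beta]$. Then
$$z\wedge y(z)=F^-\pi^2+F^+\eta^2,\qquad\langle y(z),y(z)\rangle=-2F^+F^-.$$

The left side of the first equation is polynomial. The components of $\pi^2$ have no common factor, and neither do those of $\eta^2$. So $F^\pm$ are polynomials, and they define smooth sections of $\mathcal P^{k\pm1,k\mp1}$.

By (3), $ZF^\pm=0$ and $F^+F^-=0$. By Lemma 5.1, they do not both vanish identically. Reversing the orientation if necessary, we may assume
$$F:=F^+\not\equiv0.$$
We define $m$ as in Section 6 for this orientation.

**Lemma 7.1.** *If $F_x\ne0$, then the polynomial $F_x$ has a repeated nonconstant factor, but it is not a square.*

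*Proof.* Work in the fibre over $x$. There $F^-_x=0$.

The function $w(v)=(v\wedge u(v))^+$ on $S_xM$ is real and even. It satisfies
$$|w|^2=\tfrac12,\qquad u(v)=2w(v)v.$$
Since $\sigma_{k+1}w=F_x^-\pi^2=0$ and $w$ is even, its degree is at most $k-1$. Put $U=\sigma_{k-1}w$, so that $y(z)=2U(z)z$.

As $k-1>0$ and $|w|$ is constant, $\langle U,U\rangle=0$. So $U$ is a symmetric $2\times2$ matrix of polynomials with $U_{11}U_{22}=U_{12}^2$. Unique factorization gives
$$U=c\,s^2,$$
where $c$ is a scalar polynomial and $s$ is an $S^+$-valued polynomial, both bihomogeneous.

Up to a nonzero constant, $s^2$ acts on $S^+$ by $\pi\mapsto[s,\pi]s$. Hence, up to nonzero constants,
$$y(z)=c\,[s,\pi]\,s\otimes\eta,\qquad F_x=c\,[s,\pi]^2.$$
The polynomial $[s,\pi]$ is nonzero and has positive degree. This proves the first claim.

If $F_x$ were a square, then $c$ would be a square. We could then write $U=s^2$, with $s\neq0$ of bidegree $(l,l)$ and $2l=k-1$.

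Complex conjugation on $T_xM\otimes\mathbb C$ is induced by antilinear maps $j$ of $S^\pm$ with $j^2=-1$. On $S^+$-valued polynomials of bidegree $(l,l)$, define the antilinear map
$$(\mathcal Js)(\pi,\eta)=j\,s(j\pi,j\eta).$$
It satisfies $\mathcal J^2=-(-1)^{2l}=-1$.

Since $w$ is real, $\overline{U(\bar z)}=U(z)$. So $(\mathcal Js)^2$ is a constant multiple of $s^2$, and $\mathcal Js=\zeta s$ for some $\zeta\in\mathbb C$. But then $-s=\mathcal J^2s=|\zeta|^2s$, which is impossible. $\square$

### Factoring $F$ over $M$

**Lemma 7.2.** *There are a line bundle $L$ and a factorization $F=f_1f_2$, where*
$$f_1\in C^\infty(\mathcal P^{2a,2b}\otimes L),\qquad f_2\in C^\infty(\mathcal P^{k+1-2a,\,k-1-2b}\otimes L^{-1}).$$
*Each factor has positive total degree, is nonzero almost everywhere, and satisfies an equation of the form (6).*

*Proof. Reduction to analytic metrics.* Let $\hat g=e^{2\varphi}g$ be analytic, and identify the two frame bundles by rescaling. In the direction $z$, the two connections differ by $\pm z\wedge\operatorname{grad}\varphi$. This element has $\pi$ and $\eta$ as eigenvectors, with eigenvalues that are constant multiples of $d\varphi(z)$. So in each bidegree
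$$\hat Z=e^{-\varphi}\big(Z+C\,d\varphi(z)\big)$$
for a constant $C$.

Thus $\hat Z(e^{-C\varphi}F)=0$, and the class of equations (6) is the same for both metrics. The rest of this proof uses only $ZF=0$ and Lemma 7.1, and not the sign of the curvature. We may therefore assume that $g$ is analytic.

*Analyticity of $F$.* The principal symbol of the system $ZF=0$ at a real covector $\xi\neq0$ is multiplication by the nonzero polynomial $\xi(\pi\otimes\eta)$. This is injective, so $F$ is analytic by elliptic regularity. Since $M$ is connected, every germ of $F$ is nonzero, and $F_x\ne0$ almost everywhere.

*Local factorization.* Let $\mathcal O_x$ be the ring of germs of complex-valued analytic functions at $x$, and let $\mathcal K_x$ be its fraction field. In a local analytic trivialization, $F$ lies in the unique factorization domain $\mathcal O_x[\pi,\eta]$.

By Gauss's lemma we can write $F=h^2p$ in this ring, where the coefficients of $h$ have no common factor and $p$ is square-free over $\mathcal K_x$. These conditions determine $h$ up to a unit of $\mathcal O_x$. Both $h$ and $p$ are bihomogeneous.

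The two conditions persist at nearby points. For $h$, the common zeros of its complexified coefficients have codimension at least two near $x$. For $p$, work over the fraction field of the analytic functions on a small connected neighbourhood. This field embeds in each nearby $\mathcal K_{x'}$, and square-freeness is unchanged by field extension in characteristic zero.

Hence the bidegree $(a,b)$ of $h$ is constant on $M$. The local polynomials $h^2$ differ on overlaps by nowhere vanishing analytic functions. They define a line bundle $L$ and a section $f_1$ of $\mathcal P^{2a,2b}\otimes L$. The local polynomials $p$ define $f_2$.

*Degrees.* If $p$ had degree zero, every $F_x$ would be a square, contrary to Lemma 7.1.

If $h$ had degree zero, $F$ would be square-free over $\mathcal K_x$. The forms of a given degree that have a repeated factor make up a closed algebraic set defined over $\mathbb Q$. One of its defining equations would then give a nonzero analytic germ when evaluated on $F$. So $F_{x'}$ would be nonzero and square-free at some nearby $x'$, again contrary to Lemma 7.1.

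*The equations.* The operator $Z$ is a derivation of $\mathcal O_x[\pi,\eta]$ of bidegree $(1,1)$. Let $\psi$ be an irreducible factor of $F$, and write $F=\psi^d\psi'$ with $\psi\nmid\psi'$. From $ZF=0$ we get
$$d\,\psi'\,Z\psi=-\psi\,Z\psi',$$
so $\psi$ divides $Z\psi$. By the Leibniz rule, $h$ divides $Zh$.

The quotient has bidegree $(1,1)$, so it equals $\vartheta(z)$ for a local analytic $1$-form $\vartheta$. Thus
$$Z(h^2)=2\vartheta(z)h^2,\qquad Zp=-2\vartheta(z)p.$$
Choose a Hermitian metric and a unitary connection on $L$. These equations then read $Zf_i=\theta_i(z)f_i$ for local smooth $1$-forms $\theta_i$. The forms agree on overlaps, because $f_i\ne0$ almost everywhere and null vectors span $TM\otimes\mathbb C$. $\square$

### Conclusion

Apply Proposition 6.1, for the negatively curved metric $g$, to the two factors of Lemma 7.2. Both have positive total degree, so
$$2(a-b)\,m>0,\qquad\big(2-2(a-b)\big)\,m>0.$$
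Adding these gives $m>0$, and then $0<a-b<1$. This is impossible, since $a-b$ is an integer.

Hence $k=1$, and the finite cover is Kähler by Lemma 5.1. This proves Theorem A. $\square$

## References

[B] M. Brin, *Ergodic theory of frame flows*, in Ergodic Theory and Dynamical Systems II, Progr. Math. 21, Birkhäuser, 1982.

[BG] M. Brin, M. Gromov, *On the ergodicity of frame flows*, Invent. Math. 60 (1980), 1–7.

[BK] M. Brin, H. Karcher, *Frame flows on manifolds with pinched negative curvature*, Compositio Math. 52 (1984), 275–297.

[BMS] M. L. Barberis, A. Moroianu, U. Semmelmann, *Generalized vector cross products and Killing forms on negatively curved manifolds*, Geom. Dedicata 205 (2020).

[BP] K. Burns, M. Pollicott, *Stable ergodicity and frame flows*, Geom. Dedicata 98 (2003).

[CLMS] M. Cekić, T. Lefeuvre, A. Moroianu, U. Semmelmann, *On the ergodicity of the frame flow on even-dimensional manifolds*, Invent. Math. 238 (2024); arXiv:2111.14811.

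[CLMS2] M. Cekić, T. Lefeuvre, A. Moroianu, U. Semmelmann, *Correspondence between Pestov and Weitzenböck identities*, arXiv:2305.01092.

[G] P. Gauduchon, *Structures de Weyl et théorèmes d'annulation sur une variété conforme autoduale*, Ann. Scuola Norm. Sup. Pisa 18 (1991), 563–629.

[GPSU] C. Guillarmou, G. Paternain, M. Salo, G. Uhlmann, *The X-ray transform for connections in negative curvature*, Comm. Math. Phys. 343 (2016).

[M] L. Martínez-Sandoval, *Adjoint reductions of tangent bundles of spheres*, arXiv:2608.15742.

[N] P.-A. Nagy, *On nearly-Kähler geometry*, Ann. Global Anal. Geom. 22 (2002), 167–178.

[S] U. Semmelmann, *Killing forms on $G_2$- and $\mathrm{Spin}_7$-manifolds*, J. Geom. Phys. 56 (2006).

[T] J. Thorpe, *On the curvature tensor of a positively curved 4-manifold*, Proc. 13th Biennial Seminar of the Canadian Mathematical Congress, 1972.

[ZZ] H. Zhang, S. Zhang, *Pinching and tensorial rigidity for ergodicity of frame flows*, arXiv:2608.09600.
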